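\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pn}{\|p\|_\infty}

\title{Mott law for interacting electrons in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a lattice gas in dimension $d\geq2$ with independent random site energies and a pair interaction that decays at least as $|x-y|^{-s}$, $s>d$. Particles hop, one or several at a time, with reversible rates that are exponentially small in the length of the hop. This is the standard description of phonon--assisted transport in an electron glass with screened interaction. Under a regularity assumption on the law of the site energies we prove Mott law: minus the logarithm of the DC conductivity is of order $\beta^{1/(d+1)}$, uniformly in the volume. No mean field approximation is made, and the interaction may have any sign and strength. The result covers two--dimensional electrons near a metallic gate. Mott law had been proved before for one--particle effective models.
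\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical motivations}
When the electron states of a disordered solid are strongly localized, charge moves by phonon--assisted tunnelling between the localization centers. The usual description \cite{MA}, \cite{SE}, \cite{POF} is a classical lattice gas. Each site $x$ is empty ($\eta_x=0$) or occupied ($\eta_x=1$), and a configuration $\eta$ has energy
\begin{equation}\label{ham}
H_h(\eta)=\sum_x h_x\eta_x+\sum_{\{x,y\}}J_{xy}\,\eta_x\eta_y\,.
\end{equation}
The $h_x$ are random site energies, measured from the Fermi level, and $J$ is the interaction between electrons. An electron jumps from $x$ to an empty site $y$ at a rate proportional to
\begin{equation}\label{MArate}
\exp\bigl\{-|x-y|/\xi-\beta\,[H_h(\eta')-H_h(\eta)]_+\bigr\}\,,
\end{equation}
where $\eta'$ is the configuration after the jump, $2\xi$ is the localization length and $\beta$ is the inverse temperature.

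Mott \cite{Mo} neglected $J$ and argued as follows. The sites with energy within $E$ of the Fermi level are at mutual distance $L\approx E^{-1/d}$. A hop between them costs a factor $e^{-L/\xi-\beta E}$, and the best choice of $E$ gives a conductivity
\begin{equation}\label{mott}
\sigma(\beta)\approx\exp\bigl\{-c\,\beta^{\frac1{d+1}}\bigr\}\,,\qquad \beta\gg1\,,\quad d\geq 2\,.
\end{equation}

The mathematical work on \eqref{mott} concerns two one--particle models: the resistor network of \cite{MA}, \cite{AHL} and the associated random walk. They are obtained by setting $J=0$ and treating the exclusion rule in mean field. For the random walk, a lower bound of the form \eqref{mott} is due to Faggionato, Schulz--Baldes and Spehner \cite{FSS}, and an upper bound to Faggionato and Mathieu \cite{FM}. For Poisson impurities Faggionato \cite{F} has identified the constant $c$ in both models, using percolation results from \cite{FMi}, \cite{FH}. In these papers the interaction is represented only by a density of states $|E|^\alpha$, which is put in by hand. For the lattice gas with $J=0$ and nearest neighbor jumps, hydrodynamic limits at fixed temperature are proved in \cite{FMa}, \cite{Q}.

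Real electrons interact, and whether \eqref{mott} survives the interaction is a central question of the subject. Efros and Shklovskii \cite{ES} argued that the bare Coulomb repulsion depletes the density of states at the Fermi level and changes the exponent to $1/2$. For a repulsion $|x-y|^{-s}$ their argument predicts the exponent $1/(s+1)$ when $s<d$, and Mott's exponent when $s>d$. The second case occurs for two--dimensional electrons near a metallic gate, where $s=3$ \cite{AS}, and the return to Mott law caused by a gate has been observed (see \cite{VK} and the review \cite{Sh}). These arguments treat the electrons one at a time. Pollak and others have objected that correlated sequences of hops, and simultaneous hops of several electrons, may dominate at low temperature. We refer to \cite{POF}, and to \cite{TE}, \cite{BSO} for simulations.

The interaction is not a small perturbation. The energies relevant to \eqref{mott} tend to zero with the temperature, whereas each hop changes the energies of nearby sites by an amount of order one. Moreover, \eqref{ham} includes random field ferromagnets and frustrated systems, so no decay of correlations can be assumed at low temperature.

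In this paper we prove \eqref{mott} for the interacting lattice gas itself, in the whole range $s>d$.

\subsection{Model and results}
Let $\TT=(\ZZ/N\ZZ)^d$, with the sup--distance $|x-y|$, and let $\Omega=\{0,1\}^\TT$. If $|x-y|<N/2$, we regard $y-x$ as the shortest vector of $\ZZ^d$ leading from $x$ to $y$. The environment $h=(h_x)_{x\in\TT}$ consists of i.i.d.\ random variables with density $p$. Its law is $\PP$, with expectation $\EE$. The interaction $J$ is a deterministic real symmetric matrix with zero diagonal. It may depend on $N$ and need not be translation invariant. The Gibbs measure on $\Omega$ is $\mu_h(\eta)\propto e^{-\beta H_h(\eta)}$.

Fix an integer $m\geq1$, the largest number of electrons that may move together. A \emph{hop} is a nonzero vector $v\in\{-1,0,1\}^\TT$ with $\sum_xv_x=0$ whose support $S(v)$ has at most $2m$ sites and has diameter $\diam(v)<N/4$. Its displacement is
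$$\Delta(v)=\sum_{x\in S(v)}v_x\,(x-x_0)\in\ZZ^d\,,$$
which does not depend on the choice of $x_0\in S(v)$. We write $e_x$ for the configuration with a single electron at $x$, so that one--electron hops have the form $e_y-e_x$.

The dynamics is the Markov chain that goes from $\eta$ to $\eta+v$, when the latter belongs to $\Omega$, at a rate $c(\eta,\eta+v)$ depending on $h$ and $\beta$. We always assume that it is reversible with respect to $\mu_h$. The \emph{conductivity} is the random symmetric $d\times d$ matrix $\sigma_N(\beta)$ given by the Green--Kubo variational formula
\begin{equation}\label{GK}
(u,\sigma_N(\beta)u)=\frac{\beta}{2N^d}\,\inf_{F:\Omega\to\RR}\ \sum_{\eta,v}\mu_h(\eta)\,c(\eta,\eta+v)\bigl(u\cdot\Delta(v)+F(\eta+v)-F(\eta)\bigr)^2,
\end{equation}
$u\in\RR^d$. Here and below such sums are restricted to $\eta,\eta+v\in\Omega$. Up to the factor $\beta/(2N^d)$, \eqref{GK} is the asymptotic variance per unit time of the total displacement of the electrons in direction $u$. Equivalently, $\sigma_N(\beta)$ gives the linear response of the stationary current to a uniform electric field (see \cite{Sp}). We take \eqref{GK} as the definition.

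Our main result is the following.

\begin{theo}\label{main}
Let $d\geq2$ and assume that the following conditions hold, with constants that do not depend on $N$, $m$, $\beta$.
\begin{itemize}
\item[(i)] For some $s>d$ and $J_0,A<\infty$,
\begin{equation}\label{condJ}
|J_{xy}|\leq J_0|x-y|^{-s}\quad(x\neq y)\,,\qquad \max_x\sum_y|J_{xy}|\leq A\,.
\end{equation}
\item[(ii)] The density $p$ is bounded and, for some $a>0$, it is strictly positive and Lipschitz on $[-A-2a,A+2a]$.
\item[(iii)] For some $C_0,\xi>0$, all hops satisfy
\begin{equation}\label{rateup}
c(\eta,\eta+v)\leq C_0\exp\bigl\{-\diam(v)/\xi-\beta[H_h(\eta+v)-H_h(\eta)]_+\bigr\}\,,
\end{equation}
and one--electron hops satisfy
\begin{equation}\label{ratelow}
c(\eta,\eta+v)\geq C_0^{-1}\exp\bigl\{-C_0\diam(v)-\beta[H_h(\eta+v)-H_h(\eta)]_+\bigr\}\,.
\end{equation}
\end{itemize}
Then there are positive constants $c$, $C$, $\beta_0$ and $\delta=\delta(d,s)$ such that, for all $\beta\geq\beta_0$, $N\geq\beta$ and $1\leq m\leq\beta^\delta$,
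\begin{equation}\label{result}
\exp\bigl\{-C\beta^{\frac1{d+1}}\bigr\}\,\II\ \leq\ \sigma_N(\beta)\ \leq\ \exp\bigl\{-c\,\beta^{\frac1{d+1}}\bigr\}\,\II
\end{equation}
with $\PP$--probability at least $1-\exp\{-c\,\beta^{1/(d+1)}\}$, $\II$ being the identity matrix. The bounds \eqref{result} also hold for $\EE\,\sigma_N(\beta)$. The constant $c$ depends only on $d$, $\xi$ and $\pn$.
\end{theo}

Gaussian site energies satisfy (ii) for every $A$, so in that case there is no restriction on the strength of the interaction. For bounded site energies some condition like (ii) is needed, since the Fermi level could otherwise lie in a gap. The rates \eqref{MArate} satisfy (iii) with $m=1$.

Each half of the theorem needs only part of the assumptions. The upper bound uses (i), \eqref{rateup} and the boundedness of $p$. Its constant $c$ depends neither on the interaction nor on $m$. Thus, as $\beta\to\infty$, correlated sequences of hops and many--electron hops satisfying \eqref{rateup} obey the same bound as free electrons. The lower bound uses (ii), \eqref{ratelow} and the second inequality in \eqref{condJ}, so it holds for every summable interaction.

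According to \cite{ES}, the range $s>d$ should be optimal. We prove nothing for $s\leq d$, and we do not identify the constant in the exponent. We also do not claim that $\sigma_N(\beta)$ converges as $N\to\infty$; our assumptions allow coexistence of phases.

\subsection{Overview}
In Section \ref{secW} we bound the probability that several given sites are all close to a degeneracy. The bounds hold for an arbitrary interaction. They are classical analogues of the estimates of Wegner and Minami \cite{W}, \cite{Mi}, and they rest, as does \cite{AW}, on the convexity of the logarithm of the partition function in the random field.

In Section \ref{secT} we adapt the cluster test functions of \cite{FM} to the lattice gas. This reduces the upper bound to finding a set of sites that carries almost all hops, is not altered by these hops, and does not percolate. The set of sites with energy close to the Fermi level will not do, because it changes at every hop. In Section \ref{secU} we construct a suitable set in finitely many steps. Each step makes the set sparser, which weakens the interaction among its sites and allows more of them to be removed at the next step.

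The lower bound is proved in Section \ref{secL}. The main point is that sites at the Fermi level cannot be absent from a large region. To show this we move the energy of a site to the Fermi level, and we prevent the other electrons from rearranging by shifting all other site energies slightly. The shift has bounded probabilistic cost because $J$ is summable. We conclude by a percolation argument in the spirit of \cite{AHL}, \cite{FSS}.

Finally, Section \ref{secE} treats screened Coulomb interactions and the density of states.

\section{Wegner estimates for Gibbs measures}\label{secW}

We first fix some notation. The joint law of the environment and the configuration is $\QQ(dh,\eta)=\PP(dh)\mu_h(\eta)$. For $S\subset\TT$, the configuration $\eta^S$ is obtained by flipping $\eta$ at all sites of $S$. A \emph{pattern} on $X\subset\TT$ is an element of $\{0,1\}^X$, and $\eta_X$ is the restriction of $\eta$ to $X$. The \emph{$\ell$--clusters} of a set are its connected components when sites at distance at most $\ell$ are joined.

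Given an integer $L\leq N$, we split $\ZZ/N\ZZ$ into $M=\lfloor N/L\rfloor$ intervals, each having between $L$ and $2L$ points. Products of these intervals are called \emph{$L$--boxes}, and are indexed by $(\ZZ/M\ZZ)^d$. A \emph{$*$--path} is a sequence of boxes in which consecutive indices are at sup--distance one.

\begin{lemma}\label{wegner}
Let $J$ be arbitrary and $p$ bounded. Let $X\subset\TT$ have $k\geq1$ sites, let $\lambda>0$, and put $\pi_h(\tau)=\mu_h(\eta_X=\tau)$.

\noindent{\rm(i)} The $\PP$--probability that $\pi_h(\tau)\geq e^{-k\lambda}$ for all patterns $\tau$ on $X$ is at most $(4e\pn\lambda/\beta)^k$.

\noindent{\rm(ii)} The $\PP$--probability that, for every $x\in X$, there are two patterns on $X$ which differ exactly at $x$ and both satisfy $\pi_h\geq e^{-\lambda}$ is at most $(4e\pn k\lambda/\beta)^k$.
\end{lemma}

\begin{proof}
We fix the environment outside $X$ and regard $h$ as a point of $\RR^X$. For two such points $h,h'$ and two patterns $\tau,\tau'$,
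$$\pi_h(\tau)\,\pi_{h'}(\tau')=e^{-\beta(h'-h)\cdot(\tau'-\tau)}\,\pi_h(\tau')\,\pi_{h'}(\tau)\,.$$
Since probabilities are at most one,
\begin{equation}\label{mono}
\beta\,(h'-h)\cdot(\tau'-\tau)\leq-\log\pi_h(\tau)-\log\pi_{h'}(\tau')\,.
\end{equation}
We also note that an $\ell^1$--ball of radius $2k\lambda/\beta$ in $\RR^X$ has volume $(4k\lambda/\beta)^k/k!$, hence probability at most $(4e\pn\lambda/\beta)^k$.

(i) Let $h$ and $h'$ both have the stated property. Choose $\tau,\tau'$ so that $\tau'_x-\tau_x$ is the sign of $h'_x-h_x$. Then \eqref{mono} gives $\|h'-h\|_1\leq2k\lambda/\beta$, so the event is contained in one ball as above.

(ii) If $h$ has the stated property, write the two patterns associated with $x$ as $\tau^x$ and $\tau^x+e_x$, and call $\sum_{x\in X}\tau^x$ a \emph{type} of $h$. Types belong to $\{0,\dots,k-1\}^X$, so there are at most $k^k$ of them. Let $h$ and $h'$ have a common type, realized by $(\tau^x)$ and $(\tilde\tau^x)$. If $h'_x\geq h_x$, apply \eqref{mono} with $\tau=\tau^x$, $\tau'=\tilde\tau^x+e_x$. Otherwise apply it with $\tau=\tau^x+e_x$, $\tau'=\tilde\tau^x$. In both cases
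$$\beta\,(h'-h)\cdot(\tilde\tau^x-\tau^x)+\beta\,|h'_x-h_x|\leq2\lambda\,.$$
On summing over $x$ the first terms cancel, and $\|h'-h\|_1\leq2k\lambda/\beta$. The event is therefore covered by $k^k$ balls.
\end{proof}

\section{Upper bounds via cluster test functions}\label{secT}

In this section and the next one we set
\begin{equation}\label{scales}
L=\bigl\lfloor\theta\beta^{\frac1{d+1}}\bigr\rfloor\,,\qquad E=L/\beta\,,\qquad R=L^3\,.
\end{equation}
The number $\theta\in(0,1/3]$ will be chosen in terms of $d$ and $\pn$. We assume that $\beta$ is large, $N\geq\beta$ and $m\leq L^{1/2}$. Then $2R<N/4$, $E$ is of order $L^{-d}$, and
\begin{equation}\label{ELd}
EL^d\leq\theta^{d+1}\,.
\end{equation}
The letter $C$ denotes constants that may change from line to line. These constants, the terms $o(L)$ and the meaning of ``$\beta$ large'' may depend on $\theta$, $d$, $s$, $J_0$, $C_0$, $\xi$, $\pn$, but not on $N$ or $m$. A hop is \emph{short} if its diameter is at most $L$.

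\begin{prop}\label{test}
Assume \eqref{rateup}. Let $B=B(h,\eta)\subset\TT$ be a random set with the following properties.
\begin{itemize}
\item[(A1)] If $\eta'=\eta$ outside $B(h,\eta)$, then $B(h,\eta')=B(h,\eta)$. Moreover, for each $h$, the event $\{x\in B\}$ depends only on the values of $\eta$ within distance $L^C$ of $x$.
\item[(A2)] For every $h$ and every short hop $v$,
$$\sum_{\eta:\,S(v)\not\subset B(h,\eta)}\mu_h(\eta)\,c(\eta,\eta+v)\leq e^{-L+o(L)}\,.$$
\item[(A3)] For every site $x$, the $\QQ$--probability that $x\in B$ and that the $L$--cluster of $x$ in $B$ contains a site at distance larger than $R$ from $x$ is at most $e^{-L+o(L)}$.
\end{itemize}
Then
\begin{equation}\label{trace}
\EE\,\Tr\sigma_N(\beta)\leq\exp\bigl\{-L\min(1,1/\xi)+o(L)\bigr\}\,.
\end{equation}
\end{prop}

Note that the dependence of $B$ on $h$ need not be local.

\begin{proof}
Fix a coordinate $i$. If $x\in B$ and its $L$--cluster $\Gamma$ in $B$ has diameter at most $2R$, put $f_x=\min_{z\in\Gamma}(z-x)^{(i)}$. In all other cases put $f_x=0$. We use in \eqref{GK} the $i$--th unit vector and the function
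$$F(\eta)=\sum_xf_x(h,\eta)\,\eta_x\,.$$
Let $T(\eta,v)=\Delta^{(i)}(v)+F(\eta+v)-F(\eta)$. We have $|f_x|\leq2R$, and by (A1) $f_x$ depends only on the values of $\eta$ within distance $L^C$ of $x$. Hence
\begin{equation}\label{crude}
|T(\eta,v)|\leq2m\diam(v)+L^C\,.
\end{equation}
The number of hops of diameter at most $k$ whose support contains a given site is at most
\begin{equation}\label{count}
\bigl(2(2k+1)^d+1\bigr)^{2m}\leq\exp\{C\sqrt L\,\log k\}\,,\qquad k\geq L\,.
\end{equation}
By \eqref{rateup}, \eqref{crude} and \eqref{count}, the hops that are not short contribute at most $e^{-L/\xi+o(L)}$ to \eqref{GK}.

Let now $v$ be short. If $S(v)\subset B(h,\eta)$, then $S(v)$ lies in a single $L$--cluster, and $B(h,\eta+v)=B(h,\eta)$ by (A1). If this cluster has diameter at most $2R$, then $f_x=f_{x_0}-(x-x_0)^{(i)}$ for $x,x_0\in S(v)$. Since $\sum_xv_x=0$, we get
$$F(\eta+v)-F(\eta)=\sum_xv_xf_x=-\Delta^{(i)}(v)\,,$$
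that is, $T(\eta,v)=0$. The remaining cases are covered by (A2), and by (A3) together with $c(\eta,\eta+v)\leq C_0$. Therefore
$$\EE\sum_\eta\mu_h(\eta)\,c(\eta,\eta+v)\,T(\eta,v)^2\leq e^{-L+o(L)}\,.$$
There are at most $N^de^{o(L)}$ short hops, and \eqref{trace} follows.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{main}}\label{secU}

We construct sets $B_0\supset B_1\supset\dots\supset B_{j_*+1}$ and apply Proposition \ref{test} to the last one.

\subsection{Choice of the scales}
Fix $s'\in(d,s)$, $\kappa\in(d/s',1)$ and an integer $j_*$ with $\kappa^{j_*}\leq1/4$, all depending only on $d$ and $s$. For $0\leq j\leq j_*$ define an energy and a length by
$$w_j=E^{\kappa^{j_*-j}}\,,\qquad\ell_j=w_j^{-1/s'}\,.$$
The energies $w_j$ decrease to $w_{j_*}=E$, and the lengths $\ell_j$ increase. Since $s'>d$, for large $\beta$ we have $\ell_0\leq L^{1/4}$ and $\ell_{j_*}\leq L$. With $\gamma=\kappa^{j_*}(\kappa-d/s')\in(0,1/4)$ we have
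\begin{equation}\label{gain}
LE\,\ell_0^d\leq L^{-\gamma}\,,\qquad w_j\,\ell_{j+1}^d\leq L^{-\gamma}\quad(0\leq j<j_*)\,.
\end{equation}
Indeed, $LE\ell_0^d\leq L^{1-3d/4}\leq L^{-1/2}$ because $d\geq2$, and $w_j\ell_{j+1}^d=w_{j+1}^{\kappa-d/s'}\leq E^\gamma$.

Next we set
$$b_0=3+\frac{d+1}{s-d}\,,\quad\rho=L^{b_0}\,,\quad b=db_0+1\,,\quad n=\Bigl\lceil\frac{b+1}\gamma\Bigr\rceil\,,\quad n_j=4m\,n^{j+1}\,.$$
Since $\ell_0$ is at least a fixed positive power of $L$, we can choose $\delta=\delta(d,s)>0$ so that, for large $\beta$, the bound $m\leq\beta^\delta$ implies
\begin{equation}\label{msmall}
m^{j_*+3}\leq L^{1/3}\,,\qquad m^{s+2}\leq\ell_0^{(s-s')/2}\,.
\end{equation}
In particular $m\leq L^{1/2}$. Two consequences will be used. First, by \eqref{condJ},
\begin{equation}\label{tail}
n_{j_*}\max_x\sum_{y:\,|y-x|>\rho}|J_{xy}|\leq Cm\,L^{-d-1}\leq E\,.
\end{equation}
Second, let $\mathcal S_x$ be the family of all sets of at most $n_{j_*}$ sites within distance $L$ of $x$. Then
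\begin{equation}\label{fewsets}
|\mathcal S_x|\leq e^{o(L)}\,.
\end{equation}

\subsection{Construction of the sets $B_j$}
For a hop $v$ let
$$\Phi_h(v)=\sum_\eta\min\{\mu_h(\eta),\mu_h(\eta+v)\}\,.$$
By \eqref{rateup},
\begin{equation}\label{flux}
\mu_h(\eta)\,c(\eta,\eta+v)\leq C_0\min\{\mu_h(\eta),\mu_h(\eta+v)\}\,.
\end{equation}
We define $B_0=B_0(h)$ as the union of the supports of the short hops $v$ with $\Phi_h(v)\geq e^{-L}$.

Suppose that $B_j=B_j(h,\eta)$ has been defined, with $j\leq j_*$. By a \emph{cluster of $B_j$} we mean an $(\ell_j/n_j)$--cluster. A cluster $\Gamma$ is \emph{isolated} if
\begin{equation}\label{isol}
|\Gamma|<n_j\qquad\text{and}\qquad\sum_{x\in\Gamma}\ \sum_{y\in B_j\setminus\Gamma:\,|y-x|\leq\rho}|J_{xy}|\leq w_j\,.
\end{equation}
An isolated cluster has diameter less than $\ell_j\leq L$. For a pattern $\tau$ on it put
$$H_\Gamma(\tau)=\sum_{x\in\Gamma}\tau_x\Bigl(h_x+\sum_{y\notin B_j:\,|y-x|\leq\rho}J_{xy}\eta_y\Bigr)+\sum_{\{x,y\}\subset\Gamma}J_{xy}\tau_x\tau_y\,.$$
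An isolated cluster is \emph{frozen} if there is a pattern $\tau^*$ such that $H_\Gamma(\tau)\geq H_\Gamma(\tau^*)+3w_j$ for all $\tau\neq\tau^*$. Otherwise it is \emph{resonant}. We obtain $B_{j+1}$ from $B_j$ by removing all frozen clusters, and we set $B=B_{j_*+1}$.

The function $H_\Gamma$ approximates the true energy, whatever the occupation of the rest of $B_j$. Precisely, let $\Gamma$ be isolated, and let $\zeta,\zeta'\in\Omega$ agree with $\eta$ outside $B_j$ and with each other outside $\Gamma$. By \eqref{isol} and \eqref{tail},
\begin{equation}\label{approx}
\bigl|H_h(\zeta')-H_h(\zeta)-H_\Gamma(\zeta'_\Gamma)+H_\Gamma(\zeta_\Gamma)\bigr|\leq w_j+E\leq2w_j\,.
\end{equation}

\begin{lemma}\label{A12}
The set $B$ satisfies {\rm(A1)} and {\rm(A2)}.
\end{lemma}

\begin{proof}
Fix $h$. The set $B_0$ does not depend on $\eta$, and $B_{j+1}$ is determined by $B_j$ and by the values of $\eta$ outside $B_j$. As $B\subset B_j$ for all $j$, the first part of (A1) follows by induction. To decide whether $x\in B_{j+1}$ it is enough to know $B_j$ and $\eta$ within distance $\ell_j+\rho\leq2\rho$ of $x$. This gives the second part.

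Let $v$ be a short hop. If $S(v)\not\subset B_0$, then $\Phi_h(v)<e^{-L}$, and (A2) follows from \eqref{flux}. Suppose that $S(v)\subset B_0$, and define
$$U_x=\bigl\{\zeta\in\Omega:\ H_h(\zeta^S)\leq H_h(\zeta)-E\ \text{ for some }S\in\mathcal S_x\bigr\}\,.$$
The maps $\zeta\mapsto\zeta^S$ are injective and $\beta E=L$. Hence \eqref{fewsets} gives $\mu_h(U_x)\leq e^{-L+o(L)}$.

If $S(v)\not\subset B(h,\eta)$, there is $j$ such that $S(v)\subset B_j(h,\eta)$ and some $x\in S(v)$ lies in a frozen cluster $\Gamma$ of $B_j(h,\eta)$. The configurations $\eta$ and $\eta+v$ agree outside $B_j$ and differ at $x$, so one of them differs from $\tau^*$ on $\Gamma$. By \eqref{approx}, replacing its pattern on $\Gamma$ by $\tau^*$ lowers its energy by at least $w_j\geq E$. Thus $\eta\in U_x$ or $\eta+v\in U_x$. By \eqref{flux}, the sum in (A2) is at most $2C_0\sum_{x\in S(v)}\mu_h(U_x)\leq e^{-L+o(L)}$.
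\end{proof}

\subsection{Resonant clusters}
Let $\Gamma$ be a resonant cluster of $B_j$. At least two patterns satisfy $H_\Gamma\leq\min H_\Gamma+3w_j$, and one of them differs from $\eta_\Gamma$. Hence there is a nonempty set $S_\Gamma\subset\Gamma$ such that flipping $\eta$ on $S_\Gamma$ raises $H_\Gamma$ by at most $3w_j$. We select such a set, and one site in it, by a fixed rule. The site is called the \emph{representative} of $\Gamma$, and $\Rr_j$ denotes the set of all representatives. Applying \eqref{approx} to one cluster after another, we see that for distinct resonant clusters $\Gamma_1,\dots,\Gamma_k$
\begin{equation}\label{cheap}
H_h\bigl(\eta^{S_{\Gamma_1}\cup\dots\cup S_{\Gamma_k}}\bigr)\leq H_h(\eta)+5kw_j\,.
\end{equation}

\begin{lemma}\label{reso}
For $\beta$ large, $0\leq j\leq j_*$ and every $X\subset\TT$,
$$\QQ(X\subset\Rr_j)\leq\bigl(80\pn w_j\bigr)^{|X|}\,.$$
\end{lemma}

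\begin{proof}
Let $k=|X|\geq1$, and suppose that $h$ is such that $\mu_h(X\subset\Rr_j)\geq e^{-kL}$. For each $\eta$ with $X\subset\Rr_j$, record the pattern $\eta_X$ and, for each $x\in X$, the set $S_x=S_\Gamma\in\mathcal S_x$ of the cluster $\Gamma$ represented by $x$. By \eqref{fewsets} there are at most $e^{kL}$ possible records. One of them therefore occurs on a set $G$ of configurations with $\mu_h(G)\geq e^{-2kL}$.

The sets $S_x$ of this record are disjoint and $x\in S_x$. So, for $Y\subset X$, flipping $\bigcup_{x\in Y}S_x$ changes $\eta_X$ exactly on $Y$. This map is injective, and by \eqref{cheap} it raises the energy of each $\eta\in G$ by at most $5kw_j$. As $Y$ is arbitrary and $L\leq\beta w_j$, every pattern on $X$ has $\mu_h$--probability at least $e^{-7k\beta w_j}$. Lemma \ref{wegner} (i) bounds the probability of such environments, and we obtain
$$\QQ(X\subset\Rr_j)\leq e^{-kL}+(28e\pn w_j)^k\,.$$
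Finally, $e^{-L}\leq\pn w_j$ for large $\beta$, and $28e+1<80$.
\end{proof}

\subsection{The sets $B_j$ are sparse}
Fix a site $o$. For $0\leq j\leq j_*+1$ let $\Lambda_j$ be the ball with center $o$ and radius $2(j_*+2-j)\rho$. For large $\beta$, $|\Lambda_0|\leq L^b$. A \emph{$(k,\ell)$--group} is a set of $k$ sites with diameter at most $\ell$. For $\ell\geq1$, the number of $(k,\ell)$--groups in $\Lambda_0$ is at most
\begin{equation}\label{groups}
L^b(3\ell)^{dk}\,.
\end{equation}
We say that $B_j$ is \emph{sparse} if there is a set $Z\subset B_j\cap\Lambda_j$ such that
\begin{equation}\label{sparse}
|Z|\leq K_j\,m^{j+2}L\quad\text{and}\quad(B_j\cap\Lambda_j)\setminus Z\ \text{contains no }(n_j,\ell_j)\text{--group}\,.
\end{equation}
The constants $K_j$ depend only on $d$ and $s$. They are fixed successively in the next three lemmas.

\begin{lemma}\label{start}
With $K_0=16n$ and $\beta$ large, $\PP(B_0\text{ is not sparse})\leq e^{-L}$.
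\end{lemma}

\begin{proof}
Take a maximal family of disjoint $(n_0,\ell_0)$--groups in $B_0\cap\Lambda_0$. If it has fewer than $4mL$ members, its union $Z$ satisfies \eqref{sparse}. Suppose that it has at least $4mL$ members.

For each $x\in B_0$ choose a short hop $v^x$ with $x\in S(v^x)$ and $\Phi_h(v^x)\geq e^{-L}$, and join $x$ by an edge to the other sites of $S(v^x)$. Any $k$ vertices of this graph span at most $(2m-1)k$ edges, so every subgraph has a vertex of degree at most $4m-2$. Hence the graph has a proper coloring with $4m$ colors. Since $n_0=4mn$, each group of our family contains $n$ sites of one color, and $L$ of the smaller groups so obtained have the same color. Their union $X$ has $k=nL$ sites, and $S(v^x)\cap X=\{x\}$ for each $x\in X$.

Split the sum $\Phi_h(v^x)$ according to the value of $\eta_X$. One of the parts is at least $2^{-k}e^{-L}$. This gives two patterns on $X$ that differ exactly at $x$, each with probability at least $e^{-(n+1)L}$. For a given set $X$, Lemma \ref{wegner} (ii) bounds the probability that this happens for all $x\in X$ by $(CLE)^{nL}$. We sum over all unions $X$ of $L$ disjoint $(n,\ell_0)$--groups in $\Lambda_0$. By \eqref{groups}, \eqref{gain} and the choice of $n$, the total is at most
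$$\bigl[L^b\,(C\ell_0^dLE)^n\bigr]^L\leq\bigl[CL^{b-n\gamma}\bigr]^L\leq e^{-L}\,.\qedhere$$
\end{proof}

\begin{lemma}\label{fewbad}
Let $\beta$ be large and $j\leq j_*$. If $B_j$ is sparse, then at most $K'_jm^{j+3}L$ sites of $B_j\cap\Lambda_{j+1}$ lie in clusters that are not isolated. Here $K_j'$ depends only on $d$, $s$ and $K_j$.
\end{lemma}

\begin{proof}
Take $Z$ as in \eqref{sparse} and put $B'=(B_j\cap\Lambda_j)\setminus Z$. A ball of radius $r\geq\ell_j$ can be covered by $(3r/\ell_j)^d$ sets of diameter at most $\ell_j$, so it contains at most $n_j(3r/\ell_j)^d$ sites of $B'$. Summing over dyadic shells, we get for every site $z$
\begin{equation}\label{field}
\sum_{y\in B':\,|y-z|>\ell_j/n_j}|J_{zy}|\leq Cn_j^{s+1}\ell_j^{-s}\leq\frac{w_j}{2n_j}\,.
\end{equation}
The last inequality follows from $w_j=\ell_j^{-s'}$ and \eqref{msmall}.

At most $(1+3^dn_j)|Z|$ sites of $B_j\cap\Lambda_{j+1}$ are within distance $\ell_j$ of $Z$. Let $x$ be any other site of $B_j\cap\Lambda_{j+1}$, and let $\Gamma$ be its cluster. If $|\Gamma|\geq n_j$, a connected subset of $\Gamma$ with $n_j$ sites and containing $x$ would be an $(n_j,\ell_j)$--group in $B'$. Hence $|\Gamma|<n_j$, and $\Gamma\subset B'$.

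All sites $y$ in the sum \eqref{isol} for $\Gamma$ belong to $B'\cup Z$ and are at distance larger than $\ell_j/n_j$ from $\Gamma$. By \eqref{field}, the sites $y\in B'$ contribute at most $w_j/2$. Applying \eqref{field} with $z\in Z$, we see that the contributions of the sites $y\in Z$, summed over all such clusters $\Gamma$, do not exceed $|Z|w_j/2$. So at most $|Z|$ of these clusters fail to be isolated, and they contain at most $n_j|Z|$ sites. The total count is at most $(3^d+2)n_j|Z|$.
\end{proof}

\begin{lemma}\label{step}
Let $j<j_*$. For a suitable $K_{j+1}$ and $\beta$ large,
$$\QQ(B_j\text{ is sparse and }B_{j+1}\text{ is not})\leq e^{-L}\,.$$
\end{lemma}

\begin{proof}
Take a maximal family of disjoint $(n,3\ell_{j+1})$--groups in $\Rr_j\cap\Lambda_j$. By Lemma \ref{reso}, \eqref{groups} and \eqref{gain}, the probability that it has $L$ members or more is at most
$$\bigl[L^b\,(C\ell_{j+1}^dw_j)^n\bigr]^L\leq\bigl[CL^{b-n\gamma}\bigr]^L\leq e^{-L}\,.$$
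Suppose that it has fewer members and that $B_j$ is sparse. Let $Z$ consist of the sites of $B_{j+1}\cap\Lambda_{j+1}$ whose cluster in $B_j$ either is not isolated or has its representative in a group of the family. By Lemma \ref{fewbad},
$$|Z|\leq K'_jm^{j+3}L+n_jnL\leq K_{j+1}m^{j+3}L\,.$$
All sites of $(B_{j+1}\cap\Lambda_{j+1})\setminus Z$ lie in resonant clusters of $B_j$. Since $n_{j+1}=nn_j$, an $(n_{j+1},\ell_{j+1})$--group of such sites would meet at least $n$ of these clusters. The representatives of $n$ of them would form an $(n,3\ell_{j+1})$--group in $\Rr_j\cap\Lambda_j$ disjoint from the family, which contradicts maximality. Hence $B_{j+1}$ is sparse.
\end{proof}

\subsection{Conclusion}
It remains to check (A3) at the site $o$. By Lemmas \ref{start}--\ref{step} and \eqref{msmall}, the following holds outside an event of $\QQ$--probability at most $(j_*+1)e^{-L}$:
\begin{equation}\label{mostres}
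\text{all but at most $L^{3/2}$ sites of $B\cap\Lambda_{j_*+1}$ lie in resonant clusters of $B_{j_*}$.}
\end{equation}
Suppose that \eqref{mostres} holds and that a path in $B$, with steps of length at most $L$, leads from $o$ to distance larger than $R$. Stopped when it first gets that far, the path stays in $\Lambda_{j_*+1}$. By erasing loops in the sequence of $L$--boxes that it visits, we obtain a self--avoiding $*$--path of $l=\lfloor L^2/2\rfloor$ boxes which starts at the box of $o$. Each of these boxes meets $B\cap\Lambda_{j_*+1}$.

By \eqref{mostres}, at least $l/2$ of the boxes meet a resonant cluster of $B_{j_*}$. Such a cluster has diameter less than $L$, so it meets at most $2^d$ boxes. We can therefore select $k=\lceil l/2^{d+1}\rceil$ boxes of the $*$--path and $k$ distinct sites of $\Rr_{j_*}$, one within distance $L$ of each selected box.

There are at most $3^{dl}$ choices for the $*$--path, $2^l$ for the selected boxes and $(4L)^{dk}$ for the sites. Recall that $w_{j_*}=E$. By Lemma \ref{reso} and \eqref{ELd}, the event just described has probability at most
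$$3^{dl}\,2^l\,\bigl((4L)^d\,80\pn E\bigr)^k\leq\bigl(C_d\pn\theta^{d+1}\bigr)^k\,,$$
where $C_d$ depends only on $d$. We choose $\theta\in(0,1/3]$ such that $C_d\pn\theta^{d+1}\leq1/e$. Since $k\geq L$ for large $\beta$, this proves (A3).

Together with Lemma \ref{A12}, this allows us to apply Proposition \ref{test}. For large $\beta$ we get
\begin{equation}\label{upper}
\EE\,\Tr\sigma_N(\beta)\leq\exp\bigl\{-3c\,\beta^{\frac1{d+1}}\bigr\}\,,\qquad c=\frac\theta4\min(1,1/\xi)\,.
\end{equation}
The matrix $\sigma_N(\beta)$ is nonnegative, so it is bounded by its trace. Thus the upper bound in \eqref{result} holds for $\EE\,\sigma_N(\beta)$. By Markov inequality it holds for $\sigma_N(\beta)$ outside an event of probability at most $\exp\{-2c\,\beta^{1/(d+1)}\}$.\qed

\section{Proof of the lower bound in Theorem \ref{main}}\label{secL}

In this section we use only the second bound in \eqref{condJ}, condition (ii) and \eqref{ratelow}. The scales \eqref{scales} are no longer in force. Let
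$$\varepsilon_x(h,\eta)=h_x+\sum_yJ_{xy}\eta_y$$
be the energy needed to add an electron at $x$. Given $E>0$, we call a site $x$ \emph{soft} if $\eta_x=0$ and $\varepsilon_x(h,\eta)\leq E$.

\subsection{Abundance of soft sites}

\begin{prop}\label{holes}
There are $c_1,\beta_1>0$, depending only on $p$, $A$, $a$, such that for all $\beta\geq\beta_1$, $0<E\leq\min(a,1)$ and $D\subset\TT$,
\begin{equation}\label{hole}
\QQ(D\text{ contains no soft site})\leq5\,e^{-c_1E|D|}\,.
\end{equation}
\end{prop}

We begin by describing how the environment will be modified. Fix a smooth function $\chi:\RR\to[0,1]$, equal to $1$ on $[-A-a,A+a]$ and with compact support in $(-A-2a,A+2a)$. Let $\phi_t$ be the flow of the equation $\dot r=\chi(r)$. It is the identity outside the support of $\chi$, and it satisfies $|\phi_t(r)-r|\leq|t|$ and $\phi_t'(r)\geq e^{-\|\chi'\|_\infty|t|}$. Since $\log p$ is Lipschitz on $[-A-2a,A+2a]$, there is $C_1$ such that
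\begin{equation}\label{quasi}
p(\phi_t(r))\,\phi_t'(r)\geq e^{-C_1|t|}\,p(r)\,,\qquad r,t\in\RR\,.
\end{equation}

Put $\omega_y=1-2\eta_y$. Flipping $\eta$ at $y$ changes the energy by $\omega_y\varepsilon_y$, so increasing $\omega_yh_y$ makes the site $y$ more stable. The set of sites whose occupation is in clear conflict with the environment is
$$W=W(h,\eta)=\{y:\ \omega_yh_y<-A-a\}\,.$$
We call a set $X$ \emph{separated} if it can be ordered as $x_1,\dots,x_k$ in such a way that $\sum_{i<l}|J_{x_ix_l}|\leq E/2$ for every $l$.

\begin{lemma}\label{comp}
Let $X$ be a separated set of $k$ sites, all empty in $\eta$. For $y\notin X$ put $t_y=\sum_{x\in X}|J_{xy}|$. Let $h$ and $h'$ be environments such that
\begin{equation}\label{hprime}
h'_y=\phi_{\omega_yt_y}(h_y)\quad(y\notin X)\,,\qquad\varepsilon_x(h',\eta)\in[E/2,E]\quad(x\in X)\,.
\end{equation}
Then
\begin{equation}\label{compineq}
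\mu_{h'}(\eta)\geq\bigl(2e^{A/a}\bigr)^{-k}\exp\Bigl\{-\beta\sum_{y\in W(h,\eta)\setminus X}t_y\Bigr\}\,\mu_h(\eta)\,.
\end{equation}
\end{lemma}

\begin{proof}
For $S\subset\TT\setminus X$ define
$$G(S)=H_{h'}(\eta^S)-H_{h'}(\eta)-\sum_{y\in S}t_y\,.$$
If $Y\subset X$, then
$$H_{h'}(\eta^{S\cup Y})-H_{h'}(\eta^S)=\sum_{x\in Y}\varepsilon_x(h',\eta)+\sum_{\{x,x'\}\subset Y}J_{xx'}+\sum_{x\in Y}\sum_{y\in S}J_{xy}\omega_y\,.$$
The first sum is at least $|Y|E/2$. The second is at least $-|Y|E/2$, because $X$ is separated. The third is at least $-\sum_{y\in S}t_y$. Hence
\begin{equation}\label{c1}
\frac1{\mu_{h'}(\eta)}=\sum_{Y,S}e^{-\beta[H_{h'}(\eta^{S\cup Y})-H_{h'}(\eta)]}\leq2^k\sum_Se^{-\beta G(S)}\,.
\end{equation}
If every $h_y$ had been shifted by the full amount $\omega_yt_y$, then $G(S)$ would equal $H_h(\eta^S)-H_h(\eta)$ and we would be done. We have to account for the cutoff $\chi$.

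Let $\Dd=\{y\notin X:\ \omega_yh'_y>A+a\}$. We always have $\omega_y(h'_y-h_y)\geq0$. If $y\notin X\cup\Dd\cup W$, the trajectory from $h_y$ to $h'_y$ stays in the region where $\chi=1$, and so $\omega_y(h'_y-h_y)=t_y$. It follows that
\begin{equation}\label{c2}
G(S)+\sum_{y\in S\cap\Dd}t_y\geq H_h(\eta^S)-H_h(\eta)-\sum_{y\in W\setminus X}t_y\,.
\end{equation}
Let $y\in\Dd\setminus S$. Since $\eta^S$ vanishes on $X$, we have $|\sum_zJ_{yz}\eta^S_z|\leq A-t_y$, and thus
$$G(S\cup\{y\})-G(S)=\omega_y\,\varepsilon_y(h',\eta^S)-t_y\geq\omega_yh'_y-A>a\,.$$
So, if $S$ is drawn with probability proportional to $e^{-\beta G(S)}$, each $y\in\Dd$ belongs to $S$ with probability at most $e^{-\beta a}$. Note that $\sum_yt_y\leq Ak$ and $\beta e^{-\beta a}\leq1/a$. Jensen inequality then gives
$$\sum_S\exp\Bigl\{-\beta G(S)-\beta\sum_{y\in S\cap\Dd}t_y\Bigr\}\geq e^{-Ak/a}\sum_Se^{-\beta G(S)}\,.$$
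By \eqref{c2}, the left side is at most $\exp\{\beta\sum_{y\in W\setminus X}t_y\}/\mu_h(\eta)$. Together with \eqref{c1}, this proves \eqref{compineq}.
\end{proof}

We call a site $x$ \emph{admissible} if $\eta_x=0$ and $\beta\sum_{y\in W}|J_{xy}|\leq1$. Let $q=\PP(h_x>A+a)$, which is positive by (ii).

\begin{lemma}\label{adm}
There is $c_2>0$ such that, for $\beta$ large and every $D\subset\TT$, the $\QQ$--probability that $D$ has fewer than $q|D|/4$ admissible sites is at most $2e^{-c_2|D|}$.
\end{lemma}

\begin{proof}
By Chernoff bound, outside an event of probability at most $e^{-q|D|/8}$, at least $q|D|/2$ sites $x\in D$ satisfy $h_x>A+a$. If such a site is not admissible, then $x\in W$ or $\beta\sum_{y\in W}|J_{xy}|>1$. The number of these exceptions is at most
$$\sum_{y\in W}g_y\,,\qquad\text{where}\quad g_y=\mathbf 1_{D}(y)+\beta\sum_{x\in D}|J_{xy}|\,.$$
Flipping any set $Y\subset W$ lowers the energy by at least $a|Y|$. Hence $\mu_h(Y\subset W)\leq e^{-\beta a|Y|}$ for all $Y$ and $h$.

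Let $\lambda=a/(2+2A)$ and $\beta\geq1$. Then $\lambda g_y\leq\beta a/2$ and $\lambda\sum_yg_y\leq\beta a|D|/2$. Expanding the product $\prod_y\bigl(1+\mathbf 1_W(y)(e^{\lambda g_y}-1)\bigr)$, we obtain
$$\mu_h\Bigl(e^{\lambda\sum_{y\in W}g_y}\Bigr)\leq\prod_y\bigl(1+e^{-\beta a}(e^{\lambda g_y}-1)\bigr)\leq\exp\Bigl\{\frac{\beta a}2\,e^{-\beta a/2}\,|D|\Bigr\}\,.$$
For large $\beta$ this is at most $e^{\lambda q|D|/8}$. So the probability that $\sum_{y\in W}g_y\geq q|D|/4$ is at most $e^{-\lambda q|D|/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holes}]
Let $V$ be the event that $D$ has no soft site and has at least $q|D|/4$ admissible sites. For a separated set $X\subset D$ of $k$ sites, let $V_X$ be the event that $V$ occurs and all sites of $X$ are admissible. We claim that
\begin{equation}\label{insert}
\QQ(\text{the set of soft sites in $D$ is }X)\geq(c_3E)^k\,\QQ(V_X)\,,
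\end{equation}
where $c_3=\frac14\,p_*\,e^{-1-A/a-C_1A}$ and $p_*$ is the minimum of $p$ on $[-A-2a,A+2a]$.

To prove this, fix $\eta$ with $\eta_X=0$. Its contribution to the left side is an integral of $\mu_{h'}(\eta)$ with respect to $\PP(dh')$. For $y\notin X$ we change variables by $h'_y=\phi_{\omega_yt_y}(h_y)$. By \eqref{quasi}, the density of the new variables is at least $e^{-C_1Ak}\prod_{y\notin X}p(h_y)$. We restrict $(h'_x)_{x\in X}$ to the product of the intervals given by \eqref{hprime}. These intervals lie in $[-A,A+a]$, so their product has probability at least $(p_*E/2)^k$.

Now complete $(h_y)_{y\notin X}$ to an environment $h$ in an arbitrary way, and suppose that $(h,\eta)\in V_X$. The sites of $X$ are soft for $(h',\eta)$. No other site of $D$ is, since $h'_y\geq h_y$ at the empty sites $y\notin X$. Moreover, Lemma \ref{comp} and admissibility give $\mu_{h'}(\eta)\geq(2e^{1+A/a})^{-k}\mu_h(\eta)$. Thus, for every value of $(h_x)_{x\in X}$, the integral over $(h'_x)_{x\in X}$ is at least
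$$(p_*E/2)^k\,(2e^{1+A/a})^{-k}\,\mu_h(\eta)\,\mathbf 1_{V_X}(h,\eta)\,.$$
We average this bound over $(h_x)_{x\in X}$, integrate over the other variables and sum over $\eta$. This gives \eqref{insert}.

Let $k=\lfloor c_4E|D|\rfloor$, where $c_4>0$ satisfies $c_4(1+2A)\leq q/8$ and $c_4\leq c_3q/(8e)$. We show that $\QQ(V)\leq e^{-k}$, and we may assume $k\geq1$. On the event $V$, we build a separated set by choosing admissible sites $x_1,\dots,x_k\in D$ one after another. At step $l$ we must avoid the sites already chosen and the sites $x$ with $\sum_{i<l}|J_{x_ix}|>E/2$. There are at most $k+2Ak/E\leq q|D|/8$ of these. So the number of separated sets of $k$ admissible sites in $D$ is at least
$$\frac{(q|D|/8)^k}{k!}\geq\Bigl(\frac q{8c_4E}\Bigr)^k\,.$$
The events on the left of \eqref{insert} are disjoint. Summing over $X$, we find
$$1\geq\Bigl(\frac{c_3\,q}{8c_4}\Bigr)^k\QQ(V)\geq e^k\,\QQ(V)\,.$$
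Hence $\QQ(V)\leq3e^{-c_4E|D|}$. With Lemma \ref{adm}, this gives \eqref{hole} for $c_1=\min(c_2,c_4)$.
\end{proof}

\subsection{Circuits of soft sites}
Choose $K\geq1$ such that $16\,e^{-c_1K^{d+1}/2}\leq1/e$, and set
$$L=\bigl\lceil K\beta^{\frac1{d+1}}\bigr\rceil\,,\qquad E=L/\beta\,,\qquad M=\lfloor N/L\rfloor\,.$$
We take $\beta$ large and $N\geq\beta$, so that $E\leq\min(a,1)$ and $4L<N/4$. An $L$--box is \emph{good} if it contains a soft site. Since $EL^d\geq K^{d+1}$, Proposition \ref{holes} shows that the probability that none of $k$ given boxes is good is at most $5e^{-c_1K^{d+1}k}$.

By fixing the last $d-2$ indices we divide the boxes into $M^{d-2}$ layers. We view each layer as a cylinder $(\ZZ/M\ZZ)\times\{1,\dots,M\}$, periodic in the first direction only. A \emph{crossing} is a self--avoiding $*$--path in a cylinder from its bottom row to its top row. Let $\Gg_1$ be the event that every crossing of every cylinder contains at least $M/2$ good boxes. If $\Gg_1$ fails, there is a crossing with $l\geq M$ boxes of which at least half are not good. Hence
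\begin{equation}\label{peierls}
\QQ(\Gg_1^c)\leq\sum_{l\geq M}M^{d-1}\,8^l\,2^l\cdot5\,e^{-c_1K^{d+1}l/2}\leq10\,M^{d-1}e^{-M}\,.
\end{equation}

On $\Gg_1$ each cylinder contains at least $M/2$ disjoint nearest neighbor circuits of good boxes which wind once around it. We recall the standard argument. Define the level of a box as the least number of good boxes on a $*$--path joining it to the bottom row, endpoints included. Let $1\leq i\leq\lceil M/2\rceil$. On any crossing, the first box of level at least $i$ is good and has level exactly $i$. So the good boxes of level $i$ meet every crossing. By planar duality (see \cite{K}) they contain a circuit as required, and different values of $i$ give disjoint circuits.

Choose a soft site in each good box. On $\Gg_1$ we obtain at least $M^{d-1}/2$ disjoint cycles $x_0,x_1,\dots,x_l=x_0$ of soft sites, with
$$|x_{i+1}-x_i|\leq4L\,,\qquad\sum_{i=0}^{l-1}(x_{i+1}-x_i)=(N,0,\dots,0)\,.$$
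Their lengths $l$ add up to at most $M^d$. By Cauchy--Schwarz inequality,
\begin{equation}\label{parallel}
\sum_{\text{cycles}}\frac1l\geq\frac{(M^{d-1}/2)^2}{M^d}=\frac{M^{d-2}}4\,.
\end{equation}

\subsection{Conclusion}
Let $(h,\eta)\in\Gg_1$. We add one electron to $\eta$ and move it around a cycle, keeping all other electrons fixed. The increments of $F$ along the way add up to zero. So, for any $F$ and $u$, Cauchy--Schwarz inequality gives
\begin{equation}\label{series}
\sum_{i=0}^{l-1}\bigl(u\cdot(x_{i+1}-x_i)+F(\eta+e_{x_{i+1}})-F(\eta+e_{x_i})\bigr)^2\geq\frac{N^2u_1^2}l\,.
\end{equation}
If $x$ and $y$ are distinct soft sites with $|x-y|\leq4L$, then by \eqref{ratelow}
\begin{equation}\label{weight}
\begin{split}
\mu_h(\eta+e_x)\,c(\eta+e_x,\eta+e_y)&\geq C_0^{-1}e^{-4C_0L}\min\{\mu_h(\eta+e_x),\mu_h(\eta+e_y)\}\\
&\geq C_0^{-1}e^{-(4C_0+1)L}\,\mu_h(\eta)\,.
\end{split}
\end{equation}
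The ordered pair $(\eta+e_x,\eta+e_y)$ determines $\eta$, $x$ and $y$. Hence, as $\eta$ and the cycle vary, no term of \eqref{GK} is used twice. From \eqref{parallel}, \eqref{series} and \eqref{weight} we conclude that
$$(u,\sigma_N(\beta)u)\geq\frac\beta{8C_0}\Bigl(\frac MN\Bigr)^{d-2}e^{-(4C_0+1)L}\,u_1^2\ \mu_h(\Gg_1)\,.$$

Define $\Gg_2,\dots,\Gg_d$ in the same way for the other directions, and let $\Gg=\bigcap_i\Gg_i$. Since $M/N\geq1/(2L)$ and $\max_iu_i^2\geq(u,u)/d$, there is $C$ such that, for large $\beta$,
$$\sigma_N(\beta)\geq4\,\mu_h(\Gg)\,\exp\bigl\{-C\beta^{\frac1{d+1}}\bigr\}\,\II\,.$$
By \eqref{peierls} and Markov inequality,
$$\PP\bigl(\mu_h(\Gg)<1/2\bigr)\leq20\,d\,M^{d-1}e^{-M}\leq e^{-\sqrt\beta}\,,$$
because $M\geq\beta^{2/3}/(4K)$. This proves the lower bound in \eqref{result}, both for $\EE\,\sigma_N(\beta)$ and, outside an event of probability at most $e^{-\sqrt\beta}$, for $\sigma_N(\beta)$. For large $\beta$, this probability and the one at the end of Section \ref{secU} add up to less than $\exp\{-c\,\beta^{1/(d+1)}\}$. The proof of Theorem \ref{main} is complete.\qed

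\section{Screened Coulomb interactions}\label{secE}

Consider electrons in a plane at distance $z_0$ from a metallic gate. Each electron has an image charge, and the interaction is \cite{AS}
\begin{equation}\label{gate}
J_{xy}=U\Bigl(\frac1r-\frac1{\sqrt{r^2+4z_0^2}}\Bigr)\,,
\end{equation}
where $U>0$ and $r$ is the Euclidean distance between $x$ and $y$ on the torus.

\begin{cor}
Let $d=2$. Take the interaction \eqref{gate}, the rates \eqref{MArate}, and Gaussian site energies with any mean and any positive variance. For all $U,z_0>0$ there are $c,C>0$ such that, for $\beta$ large and $N\geq\beta$,
$$e^{-C\beta^{1/3}}\,\II\leq\sigma_N(\beta)\leq e^{-c\beta^{1/3}}\,\II$$
with probability at least $1-e^{-c\beta^{1/3}}$. The constant $c$ does not depend on $U$ or $z_0$.
\end{cor}

\begin{proof}
Since $1-(1+t)^{-1/2}\leq t/2$ for $t\geq0$, we have $0\leq J_{xy}\leq2Uz_0^2|x-y|^{-3}$. So condition (i) of Theorem \ref{main} holds with $s=3$. Conditions (ii) and (iii) are immediate.
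\end{proof}

The same conclusion holds when the site energies are uniform on an interval that contains $[-A,A]$ in its interior. In any dimension $d\geq2$, Theorem \ref{main} also covers Yukawa potentials and interactions of finite range. Among the latter is the Gaussian random field Ising model, which has two phases at low temperature and weak disorder when $d\geq3$ \cite{BK}.

We end by showing that a screened interaction opens no gap at the Fermi level. In the language of \cite{FSS}, \cite{FM}, the exponent $\alpha$ of the density of states is zero.

\begin{prop}
Assume the second bound in \eqref{condJ} and condition {\rm(ii)} of Theorem \ref{main}. There are $c,C>0$ such that, for $\beta$ large, $N\geq\beta$ and $\beta^{-1}\log\beta\leq E\leq\min(a,1)$,
$$cE\leq\frac1{N^d}\sum_{x\in\TT}\QQ\bigl(\eta_x=0,\ \varepsilon_x\leq E\bigr)\leq CE\,.$$
\end{prop}

\begin{proof}
Let $k=\lceil3/(c_1E)\rceil$, which is at most $N^d$ for large $\beta$. By Proposition \ref{holes}, every set of $k$ sites contains a soft site with probability at least $1/2$. Averaging over all such sets shows that the mean density of soft sites is at least $1/(2k)$. This is the lower bound.

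If $\mu_h(x\text{ is soft})\geq E$, then both values of $\eta_x$ have $\mu_h$--probability at least $Ee^{-\beta E}\geq e^{-2\beta E}$. By Lemma \ref{wegner} (i) with $X=\{x\}$, such environments have probability at most $8e\pn E$. Hence $\QQ(x\text{ is soft})\leq(1+8e\pn)E$.
\end{proof}

\end{document}
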